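\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{conj}{Conjecture}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}{Theorem}
\numberwithin{equation}{section}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\E}{\mathbf E}
\newcommand{\PP}{\mathcal P}
\newcommand{\FF}{\mathcal F}
\newcommand{\HH}{\mathcal H}
\newcommand{\lam}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\vr}{\varrho}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Carmichael numbers with exactly thirteen prime factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Carmichael numbers are composite $n$ for which $a^n\equiv a\pmod n$ for all $a$. We show unconditionally that for each $k\ge13$, infinitely many of them have exactly $k$ prime factors. There are at least $x^{1/k-o(1)}$ such numbers up to $x$, which is the lower bound conjectured by Granville and Pomerance. Four of the prime factors come from a cycle in a sparse directed graph, and the others from an additive equation. A tree of auxiliary primes ensures that both can be found at the same time.
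\end{abstract}
\maketitle

\section{Introduction}

\subsection{} A composite number $n$ is a \emph{Carmichael number} if $a^n\equiv a\pmod n$ for all $a$. By Korselt's criterion, this happens if and only if $n$ is squarefree and $p-1\mid n-1$ for every prime $p\mid n$. Let $C_k(x)$ count the Carmichael numbers $n\le x$ with exactly $k$ prime factors. Alford, Granville and Pomerance \cite{AGP} proved that there are infinitely many Carmichael numbers, and it has recently been shown that there are $x^{1-o(1)}$ up to $x$ (see \cite{Gra} and the work cited there). In these constructions the number of prime factors tends to infinity.

For fixed $k\ge3$, Chernick \cite{Ch} gave products of $k$ linear forms, e.g.\ $(6t+1)(12t+1)(18t+1)$, which are Carmichael numbers whenever all the factors are prime. Granville and Pomerance \cite{GP} made the following prediction.

\begin{conj}\label{GPconj}
For each $k\ge3$ we have $C_k(x)=x^{1/k+o(1)}$.
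\end{conj}

They proved that $C_k(x)\le x^{2/3+o(1)}$. The lower bound follows from the Hardy--Littlewood conjecture, but we know of no published proof that $C_k(x)\to\infty$ for any $k$. Wright \cite{Wr} deduced this, for infinitely many $k$, from a weak form of Dickson's conjecture. Unconditionally, Larsen and Wright \cite{LW} showed that for every large $k$ there is at least one Carmichael number with $k$ prime factors.

We prove the lower bound in Conjecture \ref{GPconj} for all but ten values of $k$.

\begin{thm}\label{main}
Let $k\ge13$ and $\eps>0$. For all large $x$,
\[
C_k(x)\ge x^{1/k}\exp\{-(\log x)^{\eps}\}.
\]
In particular, infinitely many Carmichael numbers have exactly $k$ prime factors.
\end{thm}

\subsection{} Our numbers have four prime factors $a_is+1$ and $k-4$ prime factors $b_jDs+1$, where the $a_i$ and $b_j$ are rationals of small height. Write $a_i=y_i/w_i$, $w_5=w_1$ and $\rho=(k-4)/4$. We require that, for some integer $\lam$,
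\be\label{two}
w_i+w_{i+1}=\lam y_i\quad(1\le i\le4),\qquad \sum_j b_j=\rho\sum_i a_i.
\ee
If $s\equiv-\lam\pmod D$, then $a_is+1\equiv-w_{i+1}/w_i$, so the product of the $k$ primes is $1$ modulo $D$. The last equation in \eqref{two} supplies the rest of Korselt's criterion, provided that $s\equiv0$ and $\rho D\equiv-1$ modulo suitable powers of the primes in the $a_i$ and $b_j$.

Theorems \ref{cycles} and \ref{sums} below solve the two parts of \eqref{two}. Each applies only with small positive probability, and the two events could be disjoint. We therefore place many candidates for $s$ and $Ds$ on a tree, in such a way that a node may be paired with any of its descendants. On a long branch, two nodes must succeed together.

\begin{remark}
The number 13 arises as $4+9$. Our sieve majorant for the primes loses a factor 8, so we need nine summands $b_j$. The cases $3\le k\le12$, and the upper bound in Conjecture \ref{GPconj}, are not addressed here.
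\end{remark}

\subsection{} Averaging over $s$ to make many of the numbers $as+1$ prime is an idea of Prachar, used in \cite{AGP}. Showing by an upper bound sieve that a fixed proportion of many groups of forms contain primes is a device of Banks, Freiberg and Maynard \cite{BFM}. We use the transference method of Green and Tao \cite{Gr,GT1,GT2}, and the densification argument of Conlon, Fox and Zhao \cite{CFZ}. Our tree is a relative of the Pratt tree, each prime having a prescribed residue modulo the primes below it. We build it by iterating Linnik's theorem, as Ford, Konyagin and Luca \cite[\S1.3]{FKL} do for prime chains.

\medskip
{\bf Notation.} Fix $k\ge13$ and $0<\eps\le\frac12$. The letters $p$ and $\ell$ denote primes. The main parameter is a large integer $z$, and $J=\lfloor\sqrt z\rfloor$. A quantity is \emph{fixed} if it is independent of $z$, and \emph{basic} if it depends at most on $k$. Implied constants may depend on fixed quantities unless we say otherwise. An integer is \emph{rough} if it has no prime factor $\le z$, and $\vr$ is $\log z$ times the indicator function of the rough numbers. We write $e(\theta)=e^{2\pi i\theta}$, $\hat f(\theta)=\sum_nf(n)e(\theta n)$ and $[H]=\{1,\dots,H\}$. For $f$ on $[H]$, put $\|f\|^4=H^{-3}\int_0^1|\hat f|^4$. Expectation is denoted by $\E$.

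\section{Sieve estimates}

Throughout, $z^4\le\log T\le z^{O(1)}$ and $1/\log T\le\delta\le1$. Call a random subset $S$ of a finite set \emph{prime-like} if, for $j=4$ and $j=8$, there are random weights $\nu_j\ge0$ with
\be\label{pl}
\delta^{-1}1_S\le(2j+0.1)\nu_j,\qquad \E\,\nu_j(a_1)\cdots\nu_j(a_i)=1+O(1/z)
\ee
for $i\le j$ and distinct $a_1,\dots,a_i$. If the $a$'s are not distinct, we require the expectation to be $\ll(\log T)^{A_0}$, with $A_0$ absolute. Any subset of a prime-like set is prime-like.

Let $A$ be a sufficiently large basic constant. In all of our sums, the \emph{degenerate} terms, those with a repeated element, form a proportion $O((\log T)^{-A/10})$ of the range. They are therefore negligible.

By the Landau--Page theorem \cite[Ch.~20]{Da}, there is a number $p_0$, equal to 1 or to a prime which tends to infinity with $T$, such that
\be\label{pnt}
\pi(X;q,a)\sim\frac{X}{\phi(q)\log X}\qquad\bigl(T\le X\le T^2,\ \log q\le(\log T)^{1/3},\ (q,ap_0)=1\bigr).
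\ee

\begin{lem}\label{selberg}
Suppose that $\log Q\le(\log T)^{1/3}$, and that $Q$ is coprime to $p_0$ and divisible by all other primes $\le z$. Let $E\mid Q$ and $t=t_0+Qt'$, where $0\le t_0<Q$ and $t'$ is a random integer in $(T,2T]$. Let $a$ range over a set of positive rationals of height $z^{O(1)}$, for which $Eat_0$ is an integer and $EaQ$ is an integer with the same prime factors as $Q$. Then $\{a:Eat+1\text{ is prime}\}$ is prime-like, with $\delta=Q/(\phi(Q)\log T)$.
\end{lem}

\begin{proof}
We follow \cite[Appendix D]{GT2}. Let $R=T^{1/(2j+0.05)}$ and $Q'=Qp_0$. Take a smooth $\psi$ supported on $[-1,1]$, with $\psi(0)=1$ and $c_\psi=\int_0^1\psi'^2<1.001$. Put
\[
\nu_j(a)=\frac{\phi(Q')\log R}{c_\psi Q'}\Bigl(\sum_{d\mid Eat+1,\ (d,Q')=1}\mu(d)\psi\Bigl(\frac{\log d}{\log R}\Bigr)\Bigr)^2.
\]
The inequality in \eqref{pl} is clear. On expanding a product of at most $j$ weights, we may replace the probability of each congruence by its density, with total error $O(T^{-1/1000})$. Taking absolute values gives the bound for repeated elements.

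For distinct elements, write $\psi(u)=\int e^{-(1+i\xi)u}\Psi(\xi)\,d\xi$ with $\Psi$ rapidly decreasing. The sums over $d$ become Euler products over the primes $p\nmid Q'$, all of which exceed $z$. Each form has one root modulo such a prime. Two forms share a root only when $p$ divides the numerator of $a-a'$, and there are $O(1)$ such primes. Hence the Euler product is $1+O(1/z)$ times a product of factors
\[
\frac{\zeta^*(1+s+s')}{\zeta^*(1+s)\zeta^*(1+s')},\qquad s=\frac{1+i\xi}{\log R},\quad s'=\frac{1+i\xi'}{\log R},
\]
one for each form. Here $\zeta^*$ is $\zeta$ with the factors at $p\mid Q'$ removed. We may truncate to $|\xi|,|\xi'|\le z$. Since $\sum_{p\mid Q'}(\log p)/p\ll\log z$, we then have $s\zeta^*(1+s)=(1+O(1/z))\phi(Q')/Q'$. The lemma follows from
\[
\iint\Psi(\xi)\Psi(\xi')\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,d\xi\,d\xi'=c_\psi.\qedhere
\]
\end{proof}

For large $R\le(\log z)^{O(1)}$, let $\vr_R$ be the indicator function of the integers with no prime factor in $(R,z^{1/\log R}]$, divided by their density. Then $\vr\ll(\log R)^2\vr_R$ and $\vr_R\ll\log z$.

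\begin{lem}\label{forms}
Let $\psi_1,\dots,\psi_j$ be affine-linear forms over $\ZZ$, with $j$ and the number of variables fixed. Suppose that their linear parts are nonzero and pairwise independent modulo each prime $p\le z$ with $p\nmid\Delta$. Let $\mathcal K$ be a convex body in a box of volume $V$ whose sides are at least $z^2$.

(a) We have $\sum_{\mathcal K}\prod_i\vr(\psi_i)\ll V(\Delta/\phi(\Delta))^j$.

(b) If the linear parts are also nonzero modulo each $p\mid\Delta$, then, uniformly in $R$,
\[
\sum_{\mathcal K}\prod_i\vr_R(\psi_i)=\operatorname{vol}\mathcal K+O\Bigl(\frac VR+V\Bigl(\prod_{p\mid\Delta,\,p>R}(1-1/p)^{-j}-1\Bigr)\Bigr).
\]
\end{lem}

\begin{proof}
For squarefree $d\le z$, the number of points with $d\mid\prod\psi_i$ is $g(d)(\operatorname{vol}\mathcal K+O(V/z))$, where $g$ is multiplicative. We have $g(p)=j/p+O(1/p^2)$ for $p\nmid\Delta$, and in (b) we have $1/p\le g(p)\le j/p$ for all $p\le z$. Part (a) follows from an upper bound sieve with the primes not dividing $\Delta$. Part (b) follows from the fundamental lemma with level $z$ (see \cite[Ch.~6]{IK}).
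\end{proof}

We use (b) with $\Delta=\lam$ or $\lam\lam'$. On average over $\lam,\lam'\le4J$, the error is then $O(V/R)$.

The next lemma is the restriction theorem of Green and Tao \cite[Proposition 4.2]{GT1}, applied to a single linear form.

\begin{lem}\label{restr}
Fix $u>2$. Let $H\ge z^{10}$, $\lam\le z$, $\lam/\phi(\lam)\ll1$ and $0\le r\ll\lam H$. If $f(j)=\vr(r+\lam j)a_j$ on $[H]$, then
\[
H\int_0^1|\hat f/H|^u\ll\Bigl(\frac1H\sum_j\vr(r+\lam j)|a_j|^2\Bigr)^{u/2}.
\]
The same bound holds for the sum of $|\hat f/H|^u$ over any $1/H$-separated set.
\end{lem}

Let $X\le z^{O(1)}$. A \emph{regular weight} on $(X,2X]$ or $(X,4X]$ is a function
\[
\beta(n)=\sum_{n=\ell v}\pi(v)\,v\log\ell,
\]
where $\pi$ is a probability measure on the rough $v$ with $z\le X/v\le X^{1/2}$, and $\pi(v)\ll1/v$. Thus $\beta\ll\vr$.

\begin{lem}\label{weights}
(a) Let $W_0\ge1$ be fixed, $W=\prod_{p\le W_0}p$ and $(y_0,W)=1$. Suppose that $H\gg X$ and that $y_0+W[H]$ lies in the domain of a regular weight $\beta$. Then $b(j)=\frac{\phi(W)}W\beta(y_0+Wj)$ has mean $1+o(1)$ on $[H]$, and $\|b-1\|^4\le C/W_0+o(1)$ with $C$ absolute.

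(b) Let $z\le Y\le z^{O(1)}$, $N=JY$, and let $a\ll\vr$ be supported on $(Y,4Y]$. Uniformly in $\theta$,
\[
\sum_{2N<n\le4N}\Bigl(\sum_{y\mid n}a(y)-\sum_y\frac{a(y)}y\Bigr)e(\theta n)\ll\frac N{(\log z)^{10}}.
\]
\end{lem}

\begin{proof}
Take as major arcs the points $c/r+\xi$ with $(c,r)=1$, where $r$ and $H|\xi|$ (respectively $N|\xi|$) are at most a large power of $\log z$. Both sums are bilinear, with each variable $\gg\sqrt z$ and with coefficients $O(\log z)$. On the minor arcs, Vinogradov's estimate \cite[\S13.4]{IK} therefore saves a factor $(\log z)^{10}$.

On a major arc, $v$ and $y$ are coprime to $rW$, since they are rough. In (b), summing over $n/y$ gives $y^{-1}\sum_ne(\theta n)+O((\log z)^{O(1)})$, which suffices. In (a), apply the Siegel--Walfisz theorem to $\ell$. This gives $\hat b(c/r+\xi)=\gamma_{c,r}\hat1_{[H]}(\xi)$, with an error saving any power of $\log z$. Here $\gamma_{0,1}=1$ and $|\gamma_{c,r}|\le1/\phi(r)$, and $\gamma_{c,r}=0$ if $(r,W)>1$. Now use $\sum_{r>W_0}\phi(r)^{-3}\ll1/W_0$ on the major arcs, and $\int|\hat b|^2\ll H\log z$ on the minor arcs.
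\end{proof}

\section{Cycles of length four}

Let $(\log T)^A\le Y\le z^{O(1)}$ and $N=JY$. Let $\Omega$ be the set of integer points $(y,w)$ in $(Y,4Y]\times(N,2N]$, and put $\langle g\rangle=(YN)^{-1}\sum_\Omega g$. Let $\beta'(y)$ and $\beta(w)$ be regular weights on these intervals. Let $S\subseteq\Omega$ be prime-like and consist of pairs of rough numbers. Put $f=\delta^{-1}1_S\beta'\beta$.

For an integer $\lam$, the directed graph $\Gamma_\lam$ has an arc $w\to\lam y-w$ for each $(y,w)\in S$. Call $\lam$ \emph{$\eta$-good} if the following holds. Whenever $\HH$ is a set of quadruples of rough numbers $h_i\le N^{3/4}$ with $\sum_{\HH}(h_1h_2h_3h_4)^{-1}\le\eta$, there is a directed cycle in $\Gamma_\lam$, on distinct vertices $w_1,\dots,w_4$, such that no member of $\HH$ has $h_i\mid w_i$ for all $i$.

\begin{thm}\label{cycles}
Fix $0<\gamma<1$. There is a fixed $\eta>0$ such that, for large $z$, the following holds outside an event of probability at most $\gamma$. If $\langle f\rangle\ge\gamma$, then at least $c\gamma^4J$ integers $\lam\in(J/2,4J]$ are $\eta$-good. Here $c>0$ is absolute, and $\eta$ depends only on $\gamma$ and the constants implied in the hypotheses.
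\end{thm}

In the next two lemmas, $\lam$ and $\lam'$ are independent of $S$ and of each other. They are uniformly distributed on the set $\Lambda$ of integers in $(J/2,4J]$ with $\lam/\phi(\lam)\le C_\gamma$, where $C_\gamma$ is large. A real function $g$ on $\Omega$, which may be random but does not depend on $\lam$, is \emph{dominated} if
\[
g(y,w)\ll(1+\delta^{-1}1_S(y,w))\vr(y)\vr(w).
\]
Define
\[
\|g\|_0=\sup_{|a|,|b|\le1}|\langle g\,a(w)b(y)\rangle|,\qquad
\|g\|_\lam=\sup_{|a|\le1,\ |b|\le\vr}|\langle g\,a(w)b(\lam y-w)\rangle|.
\]
Here $a$ and $b$ are real, and in the second norm $b$ is supported on $(N,2N]$. Given $R$, put $\chi(y,w)=\frac12(1+\nu_8(y,w))\vr_R(y)$, and let $K$ denote any quantity $(\log R)^{O(1)}$. A dominated function is $\ll K\chi(y,w)\vr(w)$. Implied constants in the two proofs do not depend on the auxiliary parameters introduced there.

\begin{lem}\label{cut}
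For each fixed $\eta>0$ there is a fixed $\eta'>0$ such that, if $g$ is dominated and always satisfies $\|g\|_0\le\eta'$, then $\E\|g\|_\lam\le\eta$ for large $z$.
\end{lem}

\begin{proof}
Choose $a_\lam,b_\lam$ with $\|g\|_\lam=\langle g\,a_\lam(w)b_\lam(\lam y-w)\rangle$. For $0\le r<\lam$, put $b_{\lam,r}(j)=b_\lam(r+\lam j)$. Let $\xi_0$ be small and $\xi_{i+1}=\xi_i^2$, stopping at the first $\xi_I\le(\log z)^{-1000}$. Split each $b_{\lam,r}$ by Fourier inversion according to the size of $|\hat b_{\lam,r}|/Y$. The \emph{top piece} corresponds to sizes above $\xi_0$. The piece of level $\xi_i$ corresponds to $(\xi_{i+1},\xi_i]$, or to $[0,\xi_I]$ if $i=I$. By Lemma \ref{restr} with $u=2+\frac1{2000}$, a piece $b$ of level $\xi$ satisfies
\be\label{piece}
\sup|b|\ll\xi^{-3},\qquad\sum_j|b(j)|^2\ll\xi^{-1/1000}Y,\qquad\int|\hat b|^4\ll\xi Y^3.
\ee
For $i=I$ we have also used $|b_\lam|\le\vr$.

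Fix a level $\xi$, and let $b_\lam$ now denote the function on $\ZZ$ assembled from the pieces of that level. Put $R=\xi^{-52}$ and $\Phi(y,w)=\E_\lam a_\lam(w)b_\lam(\lam y-w)$. Two applications of Cauchy's inequality give $\langle|g\Phi|\rangle^4\ll K\langle\chi\vr_R(w)\rangle^2U$, where
\[
U=\E_{\lam,\lam'}\frac1N\sum_w\vr_R(w)\Bigl(\frac1Y\sum_y\chi(y,w)b_\lam(\lam y-w)b_{\lam'}(\lam'y-w)\Bigr)^2.
\]
We first remove the weights from $U$. Expand the square, with variables $y$ and $y+d$. Put
\[
\vartheta_d(y,w)=\vr_R(w)\chi(y,w)\chi(y+d,w)-1
\]
if both points lie in $\Omega$, and $\vartheta_d=0$ otherwise. The terms $\lam=\lam'$ are negligible. If $\Delta=\lam-\lam'\ne0$, then $u=\lam y-w$ and $u'=\lam'y-w$ determine $(y,w)$, and $u\equiv u'\pmod\Delta$. Cauchy's inequality, used twice, shows that for $|\varphi|,|\varphi'|\le1$,
\[
\langle\vartheta_d\,\varphi(u)\varphi'(u')\rangle^4\ll\frac J{|\Delta|}\cdot\frac{\Xi_d}{NY^3},
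\]
where
\[
\Xi_d=\sum_{y,w,h,h'}\ \prod_{i,i'\in\{0,1\}}\vartheta_d(y+ih+i'h',\,w+i\lam h+i'\lam'h')\ge0.
\]
The sum $\sum_d\Xi_d$ expands into 16 terms with alternating signs, all over the same convex body. The twelve linear forms which occur are pairwise independent modulo each $p\nmid\lam\lam'$. By \eqref{pl} and Lemma \ref{forms}(b), $\E\sum_d\Xi_d\ll NY^4/R$. Since $(J/|\Delta|)^{1/3}$ has bounded mean, H\"older's inequality shows that removing the weights changes $U$ by $O(\xi^{-12}R^{-1/4})=O(\xi)$ on average.

Now extend the sum over $w$ to $\ZZ$, and call the result $U_0$. With $B_d(u)=b_\lam(u)b_\lam(u+\lam d)$, and $B_d'$ defined likewise from $\lam'$,
\[
U_0=\E_{\lam,\lam'}\frac1{NY^2}\sum_{d,u'}B_d'(u')\sum_yB_d(u'+\Delta y).
\]
Here $y$ runs over an interval which depends only on $d$. By \eqref{piece}, $\sum_{d,u}B_d(u)^2\ll\xi^{-1/500}NY$. Hence
\be\label{U0}
U_0^2\ll\frac{\xi^{-1/500}}{NY}\,\E_\lam\int_0^1\sum_d|\hat B_d(\alpha)|^2\,\E_{\lam'}\min\Bigl(1,\frac1{Y\|\Delta\alpha\|}\Bigr)^2d\alpha,
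\ee
where $\|\cdot\|$ denotes distance to the nearest integer.

Let $P=\xi^{-1/3}$, and let $\mathfrak M$ be the set of $\alpha$ with $\|q\alpha\|\le P/N$ for some $1\le q\le P$. It has measure $O(P^2/N)$. Splitting $u$ into classes modulo $\lam$ and using the last bound in \eqref{piece}, we find that $\sum_d|\hat B_d(\alpha)|^2\ll\xi N^2Y$ for every $\alpha$.

Suppose that an arc of length $1/Y$ contains $\lam'\alpha$ for $\zeta J$ values of $\lam'$, where $\zeta\ge P^{-1/2}$. Two of these values differ by some $q\ll1/\zeta$, so $\|q\alpha\|\le1/Y$. Two of them differ by $jq$ with $\zeta^2J\ll j\le4J$. As $j\|q\alpha\|<\frac12$, it follows that $\|q\alpha\|\le1/(jY)\ll\zeta^{-2}/N$. Thus for $\alpha\notin\mathfrak M$ we have $\zeta\ll P^{-1/2}$, and the inner mean in \eqref{U0} is $O(P^{-1/2})$. Therefore
\[
U_0^2\ll\xi^{-1/500}(\xi P^2+\xi^{-1/500}P^{-1/2})\ll\xi^{1/7}.
\]
So $\E\langle|g\Phi|\rangle\ll\xi^{1/60}$, and all the levels together contribute $O(\xi_0^{1/60})$.

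It remains to treat the top pieces. Their spectra $\Theta_{\lam,r}$ have measure $O(\xi_0^{-3}/Y)$. Write $|Y^{-1}\sum_yg(y,w)e(\theta y)|=\vr(w)G(\theta,w)$. The top pieces contribute
\[
\ll\E_\lam\frac YN\sum_w\vr(w)\int_{\Theta_{\lam,-w}}G(\theta,w)\,d\theta.
\]
By \eqref{pl} and Lemma \ref{forms}(a), $\mathcal G=\frac YN\sum_w\vr(w)\int G^4d\theta$ has bounded mean. Let $\zeta>0$ be small and put $G_\theta=\vr\,G\,1_{G>\zeta}$. By Cauchy's inequality, the contribution is
\[
\ll\xi_0^{-3}\zeta+\xi_0^{-3/2}\Bigl(Y\int_0^1\E_\lam\sum_{c\bmod\lam}|\hat G_\theta(c/\lam)/N|^2d\theta\Bigr)^{1/2}.
\]
A reduced fraction with denominator $q$ occurs here with probability $O(1/q)$. Since $\sum_wG_\theta(w)\ll\eta'N$, the denominators $q\le P_0$ contribute $O(P_0\eta'\zeta^{-3}\mathcal G)$ to the bracket. By H\"older's inequality and Lemma \ref{restr} with $u=5/2$, those in $(q_0,2q_0]$ contribute $O(q_0^{-3/5}\zeta^{-2}\mathcal G)$. Choosing $\xi_0$, $\zeta$, $P_0$ and $\eta'$, in this order, completes the proof.
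\end{proof}

For a function $g$ on $\Omega$ and $w,u\in(N,2N]$, write $g[w,u]=g((w+u)/\lam,w)$ if this is defined, and $g[w,u]=0$ otherwise. Put
\[
\Psi_\lam(g_1,\dots,g_4)=\frac1{NY^3}\sum g_1[w_1,w_2]\,g_2[w_2,w_3]\,g_3[w_3,w_4]\,g_4[w_4,w_1].
\]

\begin{lem}\label{count}
For each fixed $\eta>0$ there is a fixed $\eta'>0$ such that, if $g_1,\dots,g_4$ are dominated and $\E\|g_1\|_\lam\le\eta'$, then $\E|\Psi_\lam(g_1,\dots,g_4)|\le\eta$ for large $z$.
\end{lem}

\begin{proof}
Consider a fixed connected bipartite graph with $v$ vertices and directed edges. A \emph{placement} assigns integers in $(N,2N]$ to its vertices, so that $y=(w+u)/\lam$ is an integer in $(Y,4Y]$ on each edge $w\to u$. Placements are parametrized by one vertex and the $y$'s on a spanning tree. In these variables, the vertices and the $y$'s are linear forms to which Lemma \ref{forms} applies with $\Delta=\lam$. So if we weight each vertex by $\vr_R$, and any chosen edges by $\chi$, the expected sum over placements is the expected number of placements plus $O(NY^{v-1}/R)$. With weights $\vr(w)$ and $(1+\delta^{-1}1_S)\vr(y)$, it is $O(NY^{v-1})$. Also, $\vr$ sums to $O(Y)$ over each class modulo $\lam$ in $(N,2N]$.

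Let $B(w_3,w_1)$ be given by $\vr(w_3)B=Y^{-1}\sum_{w_4}g_3[w_3,w_4]g_4[w_4,w_1]$, with $B=0$ if $w_3$ is not rough. Replace $B$ by 0 where $|B|>L_1$. By the bound for $K_{2,3}$, this changes $\Psi_\lam$ by $O(1/L_1)$ on average. Put
\[
D(w_2,w_3)=\frac1Y\sum_{w_1}g_1[w_1,w_2]B(w_3,w_1).
\]
By Cauchy's inequality,
\be\label{dens}
\E|\Psi_\lam|\ll\frac1{L_1}+K\Bigl(\E\frac1{NY}\sum\vr(w_2)\vr(w_3)\chi[w_2,w_3]D(w_2,w_3)^2\Bigr)^{1/2}.
\ee
Let $\chi'=\chi-1_\Omega$, and consider the mean in \eqref{dens} with $\chi'$ in place of $\chi$. Expand $D^2$, with variables $w_1,w_1'$. Apply Cauchy's inequality to duplicate $w_3$, and again to duplicate $w_2$. This bounds the mean by $KL_1^2$ times the fourth root of
\begin{multline*}
\E\frac1{NY^5}\sum\vr_R(w_1)\vr_R(w_1')\vr_R(w_3)\vr_R(w_3')\\
\times\Bigl(\sum_{w_2}\vr_R(w_2)\chi[w_1,w_2]\chi[w_1',w_2]\chi'[w_2,w_3]\chi'[w_2,w_3']\Bigr)^2.
\end{multline*}
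This is an alternating sum of 16 sums over placements of $K_{2,4}$, so it is $O(1/R)$.

We are left with $(NY)^{-1}\sum\vr(w_2)\vr(w_3)D^2$. By the bound for $K_{1,3}$, the terms with $|D|>L_2$ contribute $O(L_1^3/L_2)$ on average. In the other terms, expand one factor $D$. For fixed $w_3$, the function $g_1[w_1,w_2]$ is then multiplied by a function of $w_1$ bounded by $L_1$, and by a function of $w_2$ bounded by $L_2\vr$. Moreover $w_1\equiv-w_2\equiv w_3\pmod\lam$. Taking the worst $w_3$ in each class modulo $\lam$ gives the bound $O(L_1L_2\|g_1\|_\lam)$. Thus
\[
\E|\Psi_\lam|\ll L_1^{-1}+K\bigl(L_1^2R^{-1/4}+L_1^3/L_2+L_1L_2\eta'\bigr)^{1/2}.
\]
Choose $L_1$, $R$, $L_2$ and $\eta'$, in this order.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
By Cauchy's inequality and \eqref{pl}, $\|(\nu_4-1)\beta'\beta\|_0=o(1)$ with probability $1-o(1)$. We work on this event, and take all functions to be zero off it. Fix a small $\eta'>0$. The sparse weak regularity lemma (see \cite{CFZ}), with vertex weights $\beta'$ and $\beta$, gives $F:\Omega\to[0,9]$ such that $f^*=F\beta'\beta$ satisfies $\|f-f^*\|_0\le\eta'$. We may take $F(y,w)$ to depend on $y$ only through a partition into a fixed number of parts.

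Suppose that $\langle f\rangle\ge\gamma$, so that $\langle f^*\rangle\ge\gamma/2$. Put
\[
E_\lam=\sum_{w+u=\lam y}\beta'(y)F(y,w)F(y,u)\beta(w)\beta(u).
\]
This vanishes unless $J/2<\lam\le4J$. Applying Lemma \ref{weights}(b) on each part, we get
\[
\sum_\lam E_\lam=\sum_y\frac{\beta'(y)}y\Bigl(\sum_wF(y,w)\beta(w)\Bigr)^2+o(N^2)\gg\gamma^2N^2.
\]
By Cauchy's inequality and both parts of Lemma \ref{weights},
\[
\sum_\lam E_\lam^2\ll Y\sum_n(\beta*\beta)(n)^2\sum_{y\mid n}\beta'(y)\ll YN^3.
\]
These implied constants are absolute. Hence $E_\lam\gg\gamma^2NY$ for at least $4c\gamma^4J$ values of $\lam$. If $C_\gamma$ is large, at least $3c\gamma^4J$ of them lie in $\Lambda$.

Take such a $\lam$. The kernel $\frac19\beta'(y)F(y,w)F(y,u)$ is symmetric in $w$ and $u$, and is at most $\beta'(y)F(y,w)$. It joins the class $r$ to the class $-r$ modulo $\lam$, and each class has $\beta$-mass $O(Y)$. Let $E_{\lam,r}$ be the part of $E_\lam$ with $w\equiv r$. Two applications of Cauchy's inequality give
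\[
NY^3\,\Psi_\lam(f^*,f^*,f^*,f^*)\gg\sum_r(E_{\lam,r}/Y)^4\gg NY^3,
\]
with constants independent of $\eta'$. Now replace $f^*$ by $f$, one factor at a time, using Lemmas \ref{cut} and \ref{count}. If $\eta'$ is small, then outside an event of probability $\gamma/3$ we have $\Psi_\lam(f,f,f,f)\gg1$ for at least $2c\gamma^4J$ values $\lam\in\Lambda$. For these, $\Gamma_\lam$ has
\[
\gg Z:=\delta^4NY^3(\log z)^{-8}
\]
directed cycles on four distinct vertices.

Let $n(\mathbf h)$ count the cycles with $h_i\mid w_i$ for all $i$. The $h_i$ are coprime to $\lam$. Once $w_1$ is fixed modulo $\lam$, each $w_i$ therefore runs over a progression with difference $\lam h_i$ and with $\asymp Y/h_i\ge N^{1/5}$ terms. By Lemma \ref{forms}(a), and \eqref{pl} with $j=8$,
\[
\E\,n(\mathbf h)^2\ll(Z/h_1h_2h_3h_4)^2.
\]
The sum of $1/h$ over rough $h\le N$ is $O(1)$. So outside a further event of probability $\gamma/3$, all but $c\gamma^4J$ values $\lam\in\Lambda$ satisfy $\sum_{\mathbf h}h_1h_2h_3h_4\,n(\mathbf h)^2\ll Z^2$. For these, $\sum_\HH n(\mathbf h)\ll\eta^{1/2}Z$ by Cauchy's inequality. The theorem follows on taking $\eta$ small.
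\end{proof}

\section{Sums of nine or more multipliers}

From now on, $n=k-4\ge9$. We need two known results. The first is a form of Green's transference principle (\cite{Gr}; see \cite{Pre}). The second is the bounded case of the transference theorem of Matom\"aki, Maynard and Shao \cite{MMS}, as extended to $n$ summands by Salmensuu \cite{Sal}.

\begin{lem}\label{model}
For every $\eta_1>0$ there is an $\eta>0$ with the following property. If $H$ is large, $0\le f\le\nu$ on $[H]$ and $\|\nu-1\|\le\eta$, then some $F:[H]\to[0,1]$ satisfies $\sup|\hat f-\hat F|\le\eta_1H$.
\end{lem}

\begin{lem}\label{kneser}
There are basic constants $\eta_0,c_0>0$ with the following property. Let $H$ be large, and let $F_1,\dots,F_n:[H]\to[0,1]$ have mean at least $1/8.7$ on every progression in $[H]$ with at least $\eta_0H$ terms. Then $F_1*\dots*F_n(X)\ge c_0H^{n-1}$ for all integers $X\in[H/2,H]$.
\end{lem}

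Let $L$, $m$ and $W$ be fixed positive integers. Consider a squarefree number $w=\ell_1\cdots\ell_\omega\ge J(\log T)^A$, where $\omega$ is a fixed multiple of $L$ and $z<\ell_i\le z^2$. Cutting the list into $L$ equal parts expresses $w$ as a product of $L$ \emph{blocks}. The \emph{fibre} of $w$ is the progression
\[
\FF(w)=\{y/w:\ y\equiv w\!\!\pmod W,\ 1<Jy/w\le2\},
\]
which we identify with $[H]$, where $H\sim w/(JW)$. A \emph{cell} of level $j$ is one of the $m^{2j}$ sets of rationals
\[
\{a:\ u<m^j(Ja-1)\le u+1,\ \ a\equiv1+Wv\!\!\pmod{Wm^j}\}\qquad(0\le u,v<m^j).
\]
Call $f$ on $\FF(w)$ \emph{$\eta$-large} if it has mean at least $1/8.2$, and $0\le f\le\nu$ for some $\nu$ with $\|\nu-1\|\le\eta$.

\begin{thm}\label{sums}
There are basic constants $\eta,L,m,j_0$ such that the following holds for every fixed $W$ and large $z$. To each $\eta$-large $f$ one can assign a \emph{kind} $(\theta,i)$, where $\theta$ is a cell of level at most $j_0+1$ and $1\le i\le L$, with these properties.

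(i) The mean of $f$ on $\theta\cap\FF(w)$ is at least $1/9$.

(ii) Let $f_1$ on $\FF(CB_1)$ and $f_2$ on $\FF(CB_2)$ have the same kind $(\theta,i)$, where $B_1$ and $B_2$ are the $i$-th blocks. Let $a_1,\dots,a_4\in\theta$ have squarefree denominators dividing $B_1B_2$. Then $\frac n4(a_1+\dots+a_4)$ is a sum of $n$ distinct elements of $\operatorname{supp}f_1\cup\operatorname{supp}f_2$.
\end{thm}

\begin{proof}
Implied constants in this proof are basic. Let $m$ be a large multiple of $4\lceil2/\eta_0\rceil!$, and let $j_0=10^9m^2$. We then choose $\eta_2$, $L\ge10$, $\eta_1$ and $\eta$, in this order. Implied constants do not depend on these four. Let $F$ be given by Lemma \ref{model}. Note that $\|f\|\le\|\nu\|\ll1$.

The mean of $F$ is at least $1/8.3$. At each level, therefore, $F$ has mean at least $1/8.4$ on a proportion exceeding $10^{-3}$ of the cells. Suppose that each of these has a subcell, of the next level, with mean below $1/8.5$. Then the mean square of the cell averages increases by more than $10^{-9}m^{-2}$. Hence some cell $\theta'$ of level $j\le j_0$ has mean at least $1/8.5$ on all of its $m^2$ subcells. Let $\theta$ be a subcell whose interval lies in the middle third of that of $\theta'$. By H\"older's inequality, the sums of $f$ and $F$ over any progression differ by $O(\eta_1^{1/5}H)$. This gives (i).

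Put $E=f*f-F*F$. We choose $i$ so that the $i$-th block $B$ has two properties. First, apart from a proportion $1/(2n)$ of \emph{bad} classes of $y$ modulo $B$, the mean of $F$ on the intersection of a class with each subcell of $\theta'$ is at least $1/8.6$. Second,
\be\label{coset}
\sup_\alpha\sum_{c\bmod B}|\hat E(\alpha+c/B)|^2\le\eta_2H^4.
\ee
To see that this is possible, note that the blocks are pairwise coprime and at most $H^{1/3}$. On a subcell, the large sieve shows that the variances of the class averages, summed over the $L$ blocks, total $O(1)$. So $O(1)$ blocks fail the first property.

For the second, choose a maximizing $\alpha$ for each block. Two of the resulting cosets contain at most one pair of points within $1/H$ of each other. Remove these points, and apply the large sieve to the rest. Since $\sum|E|^2\ll H^3$ and $\hat E\ll\eta_1H^2$, the $L$ suprema total $O((1+L^2\eta_1^2)H^4)$. Thus $O(1/\eta_2)$ blocks fail \eqref{coset}, and a suitable block exists if $L$ is large.

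We turn to (ii). We take $n_1=n-4\ge5$ summands from the first fibre and $n_2=4$ from the second. The fibres have lengths $H_s\sim B_sH_0$, where $H_0=C/(JW)\to\infty$. Put $q=Wm^j$ and $a=\frac14(a_1+\dots+a_4)$. Since $4\mid m$, we have $a\in\theta'$, and the denominator of $a$ divides $\operatorname{lcm}(B_1,B_2)$. So we may write
\[
na=x_1+x_2,\qquad x_s\in(CB_s)^{-1}\ZZ,\quad x_s\equiv n_sa\pmod q.
\]
We count the representations of $na$ in which the summands from the $s$-th fibre add up to an element of $x_s+(W/C)\ZZ$. With weights $F_1$ and $F_2$, the count is
\be\label{rep}
\sum_uF_1^{*n_1}(X_1+uB_1)\,F_2^{*4}(X_2-uB_2)
\ee
for certain integers $X_1,X_2$. There are $O(H_0)$ nonzero terms.

Within $\theta'$, a class modulo $B_s$ is part of a coset of $(q/C)\ZZ$. There are $B_s^{n_s-1}$ ways to choose $n_s$ such cosets whose sum contains $x_s$, and at least half of these avoid the bad classes. Make such a choice for $s=1$ and $s=2$. Let $H'=\lfloor C/(10qJm^j)\rfloor$. In each of the $n$ cosets, let $b$ be the largest element not exceeding $a-3qH'/(4nC)$, and consider the progression $b+(q/C)[H']$. It lies in $\theta'$.

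A subprogression with at least $\eta_0H'$ terms has difference dividing $m$. Apart from a proportion $O(1/(\eta_0m))$, with an absolute constant, it is a union of intersections of the coset with subcells. So $F_s$ has mean at least $1/8.7$ on it. Elements of our $n$ progressions add up to $na$ precisely when their indices add up to a certain integer $3H'/4+O(1)$. By Lemma \ref{kneser}, \eqref{rep} is
\[
\gg B_1^{n_1-1}B_2^3H'^{\,n-1}\gg V:=H_1^{n_1-1}H_2^3H_0.
\]

Now replace $F_2$ by $f_2$ in \eqref{rep}. We have $f_2^{*4}-F_2^{*4}=E*E'$, where $E'=f_2*f_2+F_2*F_2$. Expand $F_1^{*n_1}$ as a Fourier integral, and use $\int|\hat F_1|^{n_1}\ll H_1^{n_1-1}$. The change is
\[
\ll\frac{H_1^{n_1-1}}{B_2}\sup_\alpha\sum_{c\bmod B_2}|\hat E\hat E'(\alpha+c/B_2)|\ll\eta_2^{1/2}V,
\]
by \eqref{coset} and the large sieve for $E'$. Next replace $F_1$ by $f_1$. Since $n_1\ge5$, we have $f_1^{*n_1}-F_1^{*n_1}\ll\eta_1H_1^{n_1-1}$ pointwise. Also $f_2^{*4}\ll H_2^3$, so this change is $O(\eta_1V)$.

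Hence the count with weights $f_1$ and $f_2$ is $\gg V$. It remains to discard representations with two equal summands. As $\|f_s\|\ll1$, we have $\sum f_s^2\ll H_s^{3/2}$. We may suppose that the two equal summands lie in the same fibre, because fibres with $B_1\neq B_2$ will be used below only with numerators coprime to the denominators. To cover the general case as well, we use the following simple reduction.

Split the rationals at random into $n$ classes, independently and uniformly, and restrict the $l$-th summand to the $l$-th class. Its weight becomes $f_s^{(l)}=nf_s1_{\text{class }l}$. Then
\[
\E\int|\hat f_s^{(l)}-\hat f_s|^4\ll\Bigl(\sum f_s^2\Bigr)^2.
\]
Moreover $\sum f_s^2\le\sum\nu^2\ll\eta^2H_s^{3/2}+H_s$. So some splitting has $\|f_s^{(l)}-f_s\|\ll\eta+o(1)$ for all $l$ and $s$. By H\"older's inequality, it changes the convolutions pointwise by $O((\eta+o(1))H_s^{n_s-1})$. The count is therefore still positive, and the summands are now distinct in every case.
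\end{proof}

\section{A tree of primes: proof of Theorem \ref{main}}

Take $\eta,L,m,j_0$ from Theorem \ref{sums}, and let $K_0$ be the number of kinds. Take $W_0$ so large that Lemma \ref{weights}(a) gives $\|b-1\|\le\eta/2$. Let $M\ge3$ be a basic constant, chosen below, and put
\[
\kappa=M^2+2M+3,\qquad z=\lfloor(\log x)^{\eps/(2\kappa)}\rfloor,\qquad T=\lfloor x^{1/k}e^{-3z^\kappa}\rfloor.
\]
We also use fixed integers $\omega_1,I_1,\omega_2,I_2,\dots,\omega_M,I_M$, chosen in this order. We take $\omega_1$ to be a multiple of $2L$ which is large in terms of $k$, $\eps$ and $M$. For $i<j$, we take $\omega_j$ to be a multiple of $2L\omega_i$.

\subsection{} We first describe the multipliers. Let $\PP$ be the set of primes in $(z,z^2]$. A random element of $\PP$ is chosen with probability proportional to $(\log\ell)/\ell$. A random denominator of level $j$ is a product $w=\ell_1\cdots\ell_{\omega_j}$ of independent elements of $\PP$. At level $j$, divide $(z,z^2]$ into $I_j$ intervals of equal logarithmic length. Each has probability $(1+o(1))/I_j$. The \emph{pattern} $\sigma$ of $w$ is the list of intervals containing $\ell_1,\dots,\ell_{\omega_j}$, and $\PP(\sigma)$ is the set of primes in these intervals.

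Let $\PP_j$ be the set of primes in $(z^{2j},z^{2j+2}]$. Let $N$ be a power of 2 with $N<w\le2N$, and put $Y=N/J$. Since $\omega_1$ is large, $Y\ge(\log T)^A$. Choose an integer $h\ge1$ with $Y^{1/(h+1)}=z^u$, where $2j+\frac12\le u\le2j+\frac32$. Let $v$ be a product of $h$ independent primes from $(z^{u-1/(4h)},z^u]$, each chosen with probability proportional to its reciprocal. The law of $v$ defines a regular weight $\beta'=\beta'_{j,N}$ on $(Y,4Y]$. It is supported on integers composed of primes from $\PP_j$.

The multipliers of level $j$ are the fractions $y/w$ with $w$ squarefree, $\beta'(y)>0$ and $(yw,p_0)=1$. All their numerators and denominators divide
\[
\Pi=\prod_{z<\ell\le z^{2M+2},\ \ell\ne p_0}\ell^{2\omega_M}.
\]

\subsection{} A \emph{label} of level $j$ is a pair $(\sigma,\lam)$, where $\sigma$ is a pattern of level $j$ and $\lam$ is an integer in $(J/2,4J]$. There are at most $z$ labels of each level. Form the tree with $M$ levels in which a node of level $j<M$ has one child for each label of level $j$.

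We attach distinct primes $d>\Pi$, $d\ne p_0$, to the edges. Suppose that a branch from the root has labels $(\sigma_i,\lam_i)$ and primes $d_i$, for $1\le i<M$. With $\rho=n/4$, we require that for each $\ell^e\,\|\,\Pi$,
\be\label{sign}
d_i\equiv\begin{cases}-1/\rho&\text{if }\ell\in\PP_i\cup\PP_{i+1}\cup\PP(\sigma_i),\\1&\text{otherwise}\end{cases}\pmod{\ell^e},
\ee
and that
\be\label{chain}
\lam_id_i\equiv\lam_{i+1}\pmod{d_l}\qquad(i<l<M).
\ee
Choose the primes starting from the leaves. For each edge, \eqref{sign} and \eqref{chain} prescribe one reduced class modulo $q$, where $q$ is the product of $\Pi$ and all the primes below that edge. By Linnik's theorem for the modulus $q^2$, this class contains at least $q-1$ primes in $(q,q^{O(1)}]$. There are at most $z^M$ edges, so the primes can be taken distinct, and $\log d\ll z^{M^2+M+2}$.

Let $Q_0=\Pi^3\prod_{p\le z,\,p\ne p_0}p$, and let $Q$ be the product of $Q_0$ and all the primes $d$. Then $\log Q\le z^\kappa$. Define $0\le t_0<Q$ by $t_0\equiv0\pmod{Q_0}$, and by $t_0\equiv-\lam_1\pmod{d_l}$ on every branch. Let $t$ be as in Lemma \ref{selberg}. For a node $v$ of level $i$, put $E_v=d_1\cdots d_{i-1}$. By \eqref{chain}, on every branch through $v$,
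\be\label{res}
E_vt\equiv-\lam_i\pmod{d_l}\qquad(i\le l<M).
\ee

Let $S_v$ be the set of multipliers $a$ of level $i$ for which $E_vat+1$ is prime. It is prime-like by Lemma \ref{selberg}; we put $\nu_4=\nu_8=1$ at fractions which are not multipliers. The number $E_vat+1$ is coprime to $Q_0$. For a given $w$, each prime $d$ divides it for at most one $y$. Apart from these $O(z^M)$ values of $y$, \eqref{pnt} shows that $a\in S_v$ with probability $(1+o(1))\delta$.

\subsection{} We show that each node succeeds with probability bounded below. In this subsection $c_1,c_2,\dots$ are positive basic constants. They do not depend on $M$, the $\omega_j$ or the $I_j$.

Fix a node $v$ of level $j$, and a squarefree $w$ coprime to $p_0$. The excluded $w$ have probability $o(1)$. On $\FF(w)$, put
\[
b=\frac{\phi(W)}W\beta',\qquad f=\frac{b\,1_{S_v}}{8.1\,\delta}\le\nu_4b.
\]
The mean of $f$ has expectation $1/8.1+o(1)$ and second moment at most $1+o(1)$. Also $\E\|(\nu_4-1)b\|^4=o(1)$, by \eqref{pl}. So $f$ is $\eta$-large with probability at least $3c_1$.

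It follows that, with probability at least $c_1$, the denominators giving an $\eta$-large $f$ have measure at least $c_1$. Those of some one kind $(\theta,i)$ then have measure at least $c_2=c_1/K_0$. In this case we call $v$ \emph{rich}, of kind $(\theta,i)$, and we put $S^*=\{(y,w):y/w\in S_v\cap\theta\}$. Otherwise $S^*=\emptyset$. If $v$ is rich, Theorem \ref{sums}(i) shows that
\be\label{fib}
\frac1Y\sum_y\delta^{-1}1_{S^*}(y,w)\beta'(y)\ge c_3
\ee
for a set of $w$ of measure at least $c_2$.

For a pattern $\sigma$ and a power $N$ of 2, consider the following event. The primes $\ell_2,\dots,\ell_{\omega_j}$ lie in the intervals prescribed by $\sigma$, and their product $w'$ is such that $(N/w',2N/w']$ lies in the interval prescribed for $\ell_1$. Let $P(\sigma,N)$ be its probability, and give $(\sigma,N)$ the weight $P(\sigma,N)/\log z$. For a given $\sigma$, the total weight is at most an absolute constant times the probability of $\sigma$.

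If $P(\sigma,N)$ exceeds a fixed positive number, the conditional law of $w'$ defines a regular weight $\beta=\beta_{\sigma,N}$ on $(N,2N]$. Discard the other pairs. Their total weight is as small as we please, since there are $O(\log z)$ pairs with $P(\sigma,N)>0$. Up to an arbitrarily small error in total variation, the law of $w$ is
\[
\sum_{\sigma,N}\frac{P(\sigma,N)}{\log z}\cdot\frac{\beta_{\sigma,N}(w)}w.
\]
So if $v$ is rich, \eqref{fib} shows that the pairs with $\langle\delta^{-1}1_{S^*}\beta'\beta\rangle\ge c_4$ have total weight at least $c_4$.

Apply Theorem \ref{cycles} to $S^*$ for each pair, with $\gamma$ a small multiple of $c_1c_4$. It gives a number $\eta_j>0$ which does not depend on the $\omega_l$ and $I_l$ with $l>j$. Say that $v$ \emph{succeeds} with the label $(\sigma,\lam)$ if $v$ is rich and $\lam$ is $\eta_j$-good for some $N$. Here we keep in $S^*$ only those $w$ in the support of $\beta_{\sigma,N}$. Choose $\sigma$ as the pattern of a random denominator, and $\lam$ uniformly. We conclude that $v$ succeeds with probability at least $c_5$.

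Now take $M=\lceil(K_0+2)/c_5\rceil$. Choose labels of levels $1,\dots,M$ independently of each other and of $t$. The expected number of successful nodes on the resulting branch is at least $K_0+2$. With probability at least $1/M$, there are more than $K_0$ of them. So for at least $T/M$ values of $t$, some branch contains two successful nodes of the same kind.

\subsection{} Fix such a $t$ and such a branch. Let the two nodes be $v$ and $v'$, of levels $i<j$, and let $\theta$ be the cell in their kind. At $v'$, the denominators of this kind have measure at least $c_2$. We can fix the primes outside the distinguished block, with product $C$, so that the set $\mathcal B$ of blocks $B$ for which $CB$ has this kind still has measure at least $c_2$.

Let $\HH$ be the set of quadruples $(h_1,\dots,h_4)$, each entry a product of $\omega_i/2$ primes from $\PP$, such that $h_1h_2h_3h_4$ either divides no member of $\mathcal B$, or has a prime factor in some $\PP(\sigma_l)$ with $i<l<j$. Suppose that a random product of $2\omega_i$ primes divides no member of $\mathcal B$ with probability $\zeta$. A random block consists of $\omega_j/(2L\omega_i)$ independent such products, so $c_2\le(1-\zeta)^{\omega_j/(2L\omega_i)}$. Each $\ell\in\PP$ has probability at least $(1-o(1))/\ell$. Therefore
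\[
\sum_\HH\frac1{h_1h_2h_3h_4}\le\frac{4L\omega_i\log(1/c_2)}{\omega_j}+4\omega_i\sum_{l>i}\frac{\omega_l}{I_l}\le\eta_i,
\]
provided that each of $\omega_2,I_2,\omega_3,\dots$ is large in terms of those before it.

Since $v$ succeeds, there are distinct $a_r=y_r/w_r\in S_v\cap\theta$, for $1\le r\le4$, with
\[
w_r+w_{r+1}=\lam_iy_r.
\]
The $w_r$ are composed of primes from $\PP(\sigma_i)$, and the cycle avoids those members of $\HH$ whose entries are at most $N^{3/4}$. Write $w_r=h_rh_r'$, each factor having $\omega_i/2$ primes. Both factors are at most $w_r^{2/3}\le N^{3/4}$. Hence neither $(h_r)$ nor $(h_r')$ lies in $\HH$.

Thus every $w_r$ divides $B_1B_2$ for some $B_1,B_2\in\mathcal B$, and no $w_r$ has a prime factor in $\PP(\sigma_l)$ with $i<l<j$. By Theorem \ref{sums}(ii), there are distinct $b_1,\dots,b_n\in S_{v'}$ with
\[
b_1+\dots+b_n=\rho R,\qquad R=a_1+\dots+a_4.
\]

Put $s=E_vt$ and $D=d_i\cdots d_{j-1}$. Let $\alpha_1,\dots,\alpha_k$ be the numbers $a_r$ and $Db_r$. They are distinct, and each $\alpha_rs+1$ is prime. We claim that $\mathcal N=\prod_r(\alpha_rs+1)$ is a Carmichael number. By Korselt's criterion, it suffices to show that for each prime $\ell$,
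\be\label{kor}
\operatorname{ord}_\ell(\mathcal N-1)\ge\operatorname{ord}_\ell s+\max_r\operatorname{ord}_\ell\alpha_r.
\ee
If $\ell\nmid D\Pi$, every $\alpha_r$ is a unit at $\ell$, and \eqref{kor} is trivial. If $\ell\mid D$, then $s\equiv-\lam_i\pmod\ell$ by \eqref{res}, so the right side of \eqref{kor} is 1. In this case
\[
\mathcal N\equiv\prod_{r=1}^4\Bigl(1-\frac{\lam_iy_r}{w_r}\Bigr)=\prod_{r=1}^4\Bigl(-\frac{w_{r+1}}{w_r}\Bigr)=1\pmod\ell.
\]

Finally, let $\ell^e\,\|\,\Pi$. Then $|\operatorname{ord}_\ell\alpha_r|\le e$ and $\operatorname{ord}_\ell s\ge3e$. The terms of degree at least 2 in $s$ in the expansion of $\mathcal N-1$ are therefore acceptable. It remains to show that
\[
\alpha_1+\dots+\alpha_k=(1+\rho D)R
\]
has order at least $\max_r\operatorname{ord}_\ell\alpha_r$. There are three cases.

If $\ell\in\PP_i\cup\PP_j$, then \eqref{sign} gives $\ell^e\mid1+\rho D$, while $\operatorname{ord}_\ell R\ge0$. If $\ell\mid w_1w_2w_3w_4$, then $\ell$ lies in $\PP(\sigma_i)$ and in no $\PP(\sigma_l)$ with $i<l<j$. So again $\ell^e\mid1+\rho D$, while $\operatorname{ord}_\ell R\ge-e$ and every $\operatorname{ord}_\ell\alpha_r\le0$. For any other $\ell\mid\Pi$, we have $\operatorname{ord}_\ell R\ge0\ge\operatorname{ord}_\ell\alpha_r$. This proves \eqref{kor}.

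Each prime factor of $\mathcal N$ is at most $3Q^2T\le x^{1/k}$, so $\mathcal N\le x$. A prime factor, together with its node and multiplier, determines $t$. Hence each $\mathcal N$ arises from at most $z^{O(1)}$ values of $t$, and
\[
C_k(x)\ge Tz^{-O(1)}\ge x^{1/k}\exp\{-(\log x)^\eps\}.
\]
This completes the proof of Theorem \ref{main}.

\begin{thebibliography}{MMS}

\bibitem{AGP} W. R. Alford, A. Granville and C. Pomerance, {\it There are infinitely many Carmichael numbers}, Ann. of Math. {\bf 139} (1994), 703--722.

\bibitem{BFM} W. D. Banks, T. Freiberg and J. Maynard, {\it On limit points of the sequence of normalized prime gaps}, Proc. London Math. Soc. {\bf 113} (2016), 515--539.

\bibitem{Ch} J. Chernick, {\it On Fermat's simple theorem}, Bull. Amer. Math. Soc. {\bf 45} (1939), 269--274.

\bibitem{CFZ} D. Conlon, J. Fox and Y. Zhao, {\it A relative Szemer\'edi theorem}, Geom. Funct. Anal. {\bf 25} (2015), 733--762.

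\bibitem{Da} H. Davenport, {\it Multiplicative number theory}, 3rd ed., Springer, 2000.

\bibitem{FKL} K. Ford, S. V. Konyagin and F. Luca, {\it Prime chains and Pratt trees}, Geom. Funct. Anal. {\bf 20} (2010), 1231--1258.

\bibitem{Gra} A. Granville (with Claude), {\it The number of Carmichael numbers up to $x$}, arXiv:2612.25606.

\bibitem{GP} A. Granville and C. Pomerance, {\it Two contradictory conjectures concerning Carmichael numbers}, Math. Comp. {\bf 71} (2002), 883--908.

\bibitem{Gr} B. Green, {\it Roth's theorem in the primes}, Ann. of Math. {\bf 161} (2005), 1609--1636.

\bibitem{GT1} B. Green and T. Tao, {\it Restriction theory of the Selberg sieve, with applications}, J. Th\'eor. Nombres Bordeaux {\bf 18} (2006), 147--182.

\bibitem{GT2} B. Green and T. Tao, {\it Linear equations in primes}, Ann. of Math. {\bf 171} (2010), 1753--1850.

\bibitem{IK} H. Iwaniec and E. Kowalski, {\it Analytic number theory}, Amer. Math. Soc., 2004.

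\bibitem{LW} D. Larsen and T. Wright, {\it Carmichael numbers with a specified number of prime factors}, arXiv:2510.16632.

\bibitem{MMS} K. Matom\"aki, J. Maynard and X. Shao, {\it Vinogradov's theorem with almost equal summands}, Proc. London Math. Soc. {\bf 115} (2017), 323--347.

\bibitem{Pre} S. Prendiville, {\it Four variants of the Fourier-analytic transference principle}, Online J. Anal. Comb. {\bf 12} (2017).

\bibitem{Sal} J. Salmensuu, {\it On the Waring--Goldbach problem with almost equal summands}, Mathematika {\bf 66} (2020), 255--296.

\bibitem{Wr} T. Wright, {\it Factors of Carmichael numbers and a weak $k$-tuples conjecture}, J. Aust. Math. Soc. {\bf 100} (2016), 421--429.

\end{thebibliography}
\end{document}
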